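\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\newcommand\R{{\mathbf R}}
\newcommand\C{{\mathbf C}}
\newcommand\K{{\mathcal K}}
\newcommand\NR{{\mathcal N}}
\newcommand\eps{\varepsilon}
\newcommand\dist{\operatorname{dist}}
\newcommand\wto{\rightharpoonup}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[subsection]{Remark}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}

\begin{document}

\title[An attractor for energy-critical NLS]{A concentration-compact attractor for energy-critical Schr\"odinger equations without symmetry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Tao constructed a concentration-compact attractor for mass-supercritical, energy-subcritical non-linear Schr\"odinger equations in dimensions $d\ge5$. We treat the energy-critical endpoint, for data of any size and without symmetry. Every solution bounded in $\dot H^1(\R^d)$, whether global or blowing up in finite time, splits \emph{at all late times} into a free wave, boundedly many translated and rescaled elements of a fixed compact subset of $\dot H^1$, and an error. The error tends to zero in the critical Besov space $\dot B^1_{2,q}$ for every $q>2$. In dimension six it tends to zero in $\dot H^1$ itself. In the other dimensions we obtain convergence in $\dot H^1$ outside a set of times of density zero. The main new ingredient is a gap theorem: a non-trivial solution which radiates in neither time direction cannot be small even at a single instant.
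\end{abstract}

\maketitle

\section{Introduction}

This paper concerns the asymptotic behaviour of bounded solutions of the non-linear Schr\"odinger equation
\begin{equation}\label{nls}
iu_t+\Delta u=F(u)
\end{equation}
on $\R^d$. For $d\ge5$ and nonlinearities of order $1+\frac4d<p<1+\frac4{d-2}$, Tao \cite{tao} proved that a forward-global solution bounded in $H^1$ approaches, after subtraction of a free wave, the sums of boundedly many translates of a fixed compact set. Our aim is to include the endpoint $p=1+\frac4{d-2}$. At this exponent a bound on the energy gives no uniform local theory, and bounded solutions can concentrate at several scales at once.

\subsection{Assumptions on the equation}
Throughout,
$$d\ge5,\qquad \gamma:=\frac4{d-2},\qquad p:=1+\gamma,$$
and $F:\C\to\C$ satisfies the following conditions.
\begin{itemize}
\item (Critical growth) $F(0)=0$ and $|F(z)-F(w)|\le C_0(|z|+|w|)^\gamma|z-w|$.
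\item (Real potential) $\operatorname{Im}(\bar zF(z))=0$.
\end{itemize}
These follow from the structural hypotheses of \cite{tao} with the critical value of $p$. The main example is the focusing power $F(z)=-|z|^\gamma z$.

The \emph{hull} of $F$ is the closure of $\{\mu^{-p}F(\mu\,\cdot):\mu>0\}$ under locally uniform convergence. It is compact, and its members satisfy both conditions with the same $C_0$. For a pure power it consists of $F$ alone.

\subsection{Assumptions on the solution}
Let $H:=\dot H^1(\R^d)$. A \emph{solution of energy at most $E$} on an interval $I$ is a weakly continuous map $u:I\to H$ with $\sup_I\|u(t)\|_H^2\le E$ such that
\begin{equation}\label{duhamel}
e^{-it_2\Delta}u(t_2)-e^{-it_1\Delta}u(t_1)=-i\int_{t_1}^{t_2}e^{-is\Delta}F(u(s))\,ds
\end{equation}
in $\dot H^{-1}$ for all $t_1,t_2\in I$. We study solutions on $[0,T)$ with $0<T\le\infty$. This covers bounded global strong solutions and type II blowup solutions. Put
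$$\ell(t):=t\ \hbox{ if }T=\infty,\qquad \ell(t):=T-t\ \hbox{ if }T<\infty.$$
A measurable set of times has \emph{density zero} if its relative measure in $I_\tau:=\{t:\tau\le\ell(t)\le2\tau\}$ tends to zero as these intervals approach $T$.

\subsection{The soliton resolution conjecture}
The conjecture predicts that, at least generically, a bounded solution decouples into radiation and solitons. For the energy-critical wave equation such a decomposition is known along a sequence of times in dimensions three to five \cite{djkm}, and at all times for radial data (see \cite{jl} and its references). For non-integrable Schr\"odinger equations, Tao's theorem is a weak form of the conjecture in which solitons are replaced by elements of a compact set. Recent subcritical developments include \cite{jia,hjw}.

For the energy-critical Schr\"odinger equation, Kenig and Merle \cite{km} and Killip and Visan \cite{kv} proved scattering below the ground state. The closest result we know for solutions of arbitrary size is due to Duyckaerts, Kenig and Merle \cite{dkm}. In dimensions three to five they show that a bounded non-scattering solution converges weakly, after modulation and along one sequence of times, to a solution with the compactness property.

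Jendrej \cite{jendrej} ($d\ge7$) and Jendrej, Li and Xu \cite{jlx} ($d=6$) constructed two-bubble solutions. Thus an endpoint version of Tao's theorem must allow dilations. A three-dimensional example of Chung and Han \cite{ch} indicates that one should also let the profiles depend on the sequence of times.

\subsection{Main results}
Let $G$ be the group of unitary operators
$$gf(x)=\lambda^{-\frac{d-2}2}f\Big(\frac{x-y}\lambda\Big),\qquad \lambda>0,\ y\in\R^d,$$
on $H$. We call $\lambda$ the scale of $g$. We write $g_n\to\infty$ if $|\log\lambda_n|+|y_n|\to\infty$; in that case $g_nf\wto0$ for every $f\in H$. For $X\subset H$, let $JX$ be the set of sums of $J$ elements of $X$. As in \cite{tao}, a set is \emph{$G$-precompact with $J$ components} if it lies in $J(GK)$ for some compact $K\subset H$.

\begin{definition}[Non-radiating solutions]
Let $\NR_E$ be the set of solutions $U:\R\to H$ of energy at most $E$, with nonlinearity in the hull of $F$, such that $e^{-it\Delta}U(t)\wto0$ both as $t\to+\infty$ and as $t\to-\infty$. Put $\K_E:=\{U(0):U\in\NR_E\}$.
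\end{definition}

The set $\K_E$ contains $0$, is $G$-invariant, and contains the whole orbit of each $U\in\NR_E$.

\begin{theorem}[Attractor at the critical exponent]\label{main}
Let $E>0$. There is an integer $J=J(d,C_0,E)$ with the following properties.
\begin{itemize}
\item[(i)] $\K_E$ is closed and $G$-precompact in $H$ with $J$ components. Its elements belong to $L^2$.
\item[(ii)] Let $u$ be a solution on $[0,T)$ of energy at most $E$. Then $e^{-it\Delta}u(t)$ has a weak limit $u_+\in H$ as $t\to T$. Every sequence $t_n\to T$ has a subsequence along which
\begin{equation}\label{decomp}
u(t_n)=e^{it_n\Delta}u_++\sum_{j=1}^{J'}g_{j,n}w_j+r_n,
\end{equation}
where $0\le J'\le J$, $w_j\in\K_E\setminus\{0\}$, $g_{j,n}\in G$, and
$$r_n\to0\quad\hbox{in }L^{\frac{2d}{d-2}}\hbox{ and in }\dot B^1_{2,q}\hbox{ for every }q>2.$$
Moreover $g_{j,n}^{-1}g_{k,n}\to\infty$ for $j\ne k$, and the scales obey $\lambda_{j,n}^2=o(\ell(t_n))$.
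\end{itemize}
In particular, for every $q>2$,
$$\lim_{t\to T}\dist_{\dot B^1_{2,q}}\big(u(t)-e^{it\Delta}u_+,\,J\K_E\big)=0.$$
\end{theorem}

Since $H=\dot B^1_{2,2}$, the only loss here is in the summation index. The next result removes it in three situations.

\begin{theorem}[Convergence in the energy norm]\label{energy}
With $u$ as in Theorem \ref{main},
\begin{equation}\label{distH}
\dist_H\big(u(t)-e^{it\Delta}u_+,\,J\K_E\big)\to0
\end{equation}
holds
\begin{itemize}
\item[(a)] as $t\to T$, if $d=6$;
\item[(b)] as $t\to T$, if $u$ is spherically symmetric;
\item[(c)] as $t\to T$ outside a set of density zero, in general.
\end{itemize}
In cases \textup{(a)} and \textup{(b)} we have $r_n\to0$ in $H$ in \eqref{decomp}.
\end{theorem}

\begin{corollary}[Finite mass data]\label{masscor}
If in addition $u(0)\in L^2$, then the scales in \eqref{decomp} are bounded above and $r_n\to0$ in $L^2$. Thus $r_n\to0$ in $H^s$ for $0\le s<1$, and in $H^1$ in cases \textup{(a)} and \textup{(b)}.
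\end{corollary}

\begin{remark}
We do not know whether the exceptional set in (c) can be dropped for non-radial solutions when $d\ne6$. We also do not show that $\K_E$ consists of solitons. The members of $\NR_E$ are solutions in the weak sense above, and we do not claim that they are strongly continuous or determined by their data.
\end{remark}

\subsection{Organisation of the paper}
Section \ref{notation} fixes notation. In Section \ref{local} we replace the missing local theory by an $L^2$ comparison between a solution and a free wave. Section \ref{prelim} shows that every profile of $u(t)-e^{it\Delta}u_+$ lies in $\K_E$.

Section \ref{gapsec} contains the gap theorem, which bounds the number of profiles. Small data theory does not give this, since a weak limit could contain a bubble which has shrunk to a point at the instant under consideration.

Section \ref{ddsec} adapts the double Duhamel argument of \cite{tao}. At the critical exponent that argument diverges logarithmically, and we recover a power from the Stein--Tomas theorem. The attractor is constructed in Section \ref{attractor}, Theorem \ref{energy} is proved in Section \ref{energysec}, and the assertions about $L^2$ are proved in Section \ref{masssec}. An appendix gives a criterion for $G$-precompactness.

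\section{Notation}\label{notation}

Implied constants may depend on $d,C_0,E$, and all solutions have energy at most $E$. The Littlewood--Paley operator $P_{\le M}$, $M>0$, has symbol $\varphi(\xi/M)$, where $\varphi$ is smooth, radial, equal to $1$ on $|\xi|\le1$ and supported in $|\xi|\le2$. We put $P_{>M}:=1-P_{\le M}$ and $P_N:=P_{\le N}-P_{\le N/2}$, with $N$ always dyadic. The $\dot B^1_{2,q}$ norm of $f$ is the $\ell^q$ norm of $(\|P_Nf\|_H)_N$. The bracket $\langle\cdot,\cdot\rangle$ is the $L^2$ pairing.

It is convenient to index Lebesgue norms by their scaling:
$$\|f\|_{[s]}:=\|f\|_{L^{2d/(d-2s)}},\qquad |s|\le d/2.$$
Thus $\|f\|_{[0]}=\|f\|_2$ and $\|f\|_{[1]}\lesssim\|f\|_H$. H\"older's inequality reads $\|Vf\|_{[s-b]}\le\|V\|_{L^{d/b}}\|f\|_{[s]}$, and the dispersive estimate is
\begin{equation}\label{disp}
\|e^{it\Delta}f\|_{[\beta]}\lesssim|t|^{-\beta}\|f\|_{[-\beta]},\qquad0\le\beta\le d/2.
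\end{equation}
Fix an exponent $a=a(d)$ with $1<a<\min(p,3/2)$. Since $d\ge5$, we may take $\beta=1+a>2$ in \eqref{disp}. By H\"older's inequality,
\begin{equation}\label{power}
\big\||f|^p\big\|_{[-1-a]}\le\|f\|_2^a\|f\|_{[1]}^{p-a}.
\end{equation}

We use G\'erard's profile decomposition \cite{gerard} in the following form. A bounded sequence $f_n$ in $H$ has a subsequence for which there are $J^*\in\{0,1,\dots,\infty\}$, non-zero $w_j\in H$ and $g_{j,n}\in G$, $1\le j\le J^*$, with $g_{j,n}^{-1}g_{k,n}\to\infty$ for $j\neq k$ and
\begin{equation}\label{gerard}
\begin{gathered}
g_{j,n}^{-1}f_n\wto w_j,\qquad \sum_j\|w_j\|_H^2\le\limsup_n\|f_n\|_H^2,\\
\lim_{J\to J^*}\limsup_n\Big\|f_n-\sum_{j\le J}g_{j,n}w_j\Big\|_{[1]}=0.
\end{gathered}
\end{equation}

\section{Local estimates}\label{local}

\subsection{Fixed-time estimates}
If $\|f\|_H^2\le E$, then $F(f)=Vf$ with $V$ real and $|V|\lesssim|f|^\gamma$. Also $|\nabla F(f)|\lesssim|f|^\gamma|\nabla f|$. Hence
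\begin{equation}\label{fixed}
\|V\|_{L^{d/2}}+\|F(f)\|_{\dot H^{-1}}+\|F(f)\|_{[-1]}+\|\nabla F(f)\|_{[-2]}\lesssim1.
\end{equation}
By \eqref{disp} and Bernstein's inequality, $\|P_Ne^{it\Delta}F(f)\|_{[2]}\lesssim\min(N|t|^{-1},N^{-1}|t|^{-2})$. Summing in $N$ gives
\begin{equation}\label{decay}
\|e^{it\Delta}F(f)\|_{[2]}\lesssim|t|^{-3/2}.
\end{equation}

\subsection{Local-in-time estimates}
Let $u$ be a solution on an interval $I\ni0$, and write $F(u)=Vu$.

\begin{lemma}[Relative mass]\label{relmass}
Let $z(t)=e^{it\Delta}z_0$, where $z_0\in H$ and $u(0)-z_0\in L^2$. Then $W:=u-z$ takes values in $L^2$, the function $\|W\|_2^2$ is locally absolutely continuous, and
$$\Big|\frac d{dt}\|W\|_2^2\Big|\le2\int|V||z||W|\,dx\lesssim\|z\|_{[2]}\|W\|_2.$$
In particular finite mass is conserved, and a solution which vanishes at one time vanishes identically.
\end{lemma}

\begin{proof}
By \eqref{duhamel}, $W(t)-e^{it\Delta}W(0)$ is locally bounded in $\dot H^{-1}\cap H\subset L^2$. Thus $W\in L^\infty_{\rm loc}H^1$ and $W_t=i\Delta W-iF(u)\in L^\infty_{\rm loc}H^{-1}$. It follows that $\|W\|_2^2$ is locally absolutely continuous, with derivative $2\operatorname{Im}\int Vu\overline W$. Since $V$ is real, this equals $2\operatorname{Im}\int Vz\overline W$. For the last sentence take $z_0=0$.
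\end{proof}

This suggests measuring a distribution $h$ at time scale $\tau>0$ by
$$k^\pm_\tau(h):=\inf_{h=h_1+h_2}\Big(\tau^{-1/2}\|h_1\|_2+\tau^{1/2}\sup_{0\le\pm t\le\tau}\|e^{it\Delta}h_2\|_{[2]}\Big),\qquad k_\tau:=\max(k^+_\tau,k^-_\tau).$$
These quantities are subadditive and compatible with the scaling of $H$. Taking $h_2=P_{\le\tau^{-1/2}}h$ gives
\begin{equation}\label{kenv}
k_\tau(h)\lesssim\sum_N\min\Big(N\sqrt\tau,\frac1{N\sqrt\tau}\Big)\|P_Nh\|_H\lesssim\|h\|_H.
\end{equation}

\begin{lemma}\label{klemma}
Let $\eta,\Lambda>0$ and suppose $k^\pm_{\Lambda^2}(u(0))\le\eta$. For $t\in I$ with $0\le\pm t\le\Lambda^2$ we have
\begin{equation}\label{wbound}
\|u(t)-e^{it\Delta}u(0)\|_2\lesssim\eta\Lambda,
\end{equation}
and the set $\Omega:=\{x:|u(t,x)|\ge\eta\Lambda^{-(d-2)/2}\}$ satisfies
\begin{equation}\label{level}
|\Omega|\lesssim\Lambda^d,\qquad\|u(t)\|_{L^2(\Omega)}\lesssim\eta\Lambda.
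\end{equation}
\end{lemma}

\begin{proof}
Rescale to $\Lambda=1$. Choose $u(0)=h_1+h_2$ with both terms in the definition of $k_1^\pm$ at most $2\eta$. Let
$$z_0:=P_{\le M}h_2=P_{\le M}u(0)-P_{\le M}h_1\in H.$$
Then $u(0)-z_0=P_{\le M}h_1+P_{>M}u(0)$ has $L^2$ norm $O(\eta)$ for large $M$. By Lemma \ref{relmass}, $u(t)=W(t)+z(t)$ with $\|W(t)\|_2+\|z(t)\|_{[2]}\lesssim\eta$. Since $u(t)-e^{it\Delta}u(0)=W(t)-e^{it\Delta}W(0)$, we obtain \eqref{wbound}. Chebyshev's inequality bounds $|\Omega|$, and H\"older's inequality then bounds $\|z(t)\|_{L^2(\Omega)}$.
\end{proof}

\section{Preliminary asymptotic analysis}\label{prelim}

Let $u$ be a solution on $[0,T)$. As $t_1,t_2\to T$, the right side of \eqref{duhamel} tends to zero: in $\dot H^{-1}$ if $T<\infty$, and in the norm $\|\cdot\|_{[2]}$ if $T=\infty$, by \eqref{decay}. So $e^{-it\Delta}u(t)$ has a weak limit $u_+$ in $H$. The \emph{weakly bound component} $v(t):=u(t)-e^{it\Delta}u_+$ obeys $\|v(t)\|_H^2\le4E$ and
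\begin{equation}\label{twosided}
v(t)=i\int_t^Te^{i(t-s)\Delta}F(u(s))\,ds=e^{it\Delta}v(0)-i\int_0^te^{i(t-s)\Delta}F(u(s))\,ds.
\end{equation}
Improper integrals are understood as weak limits. A member $U$ of $\NR_E$ satisfies the same identities with $U$ in place of $u$ and $v$, with endpoints $\pm\infty$, and with no free term.

Since $e^{-it\Delta}v(t)\wto0$, and the frequency tails of $v(0)$ are small in $H$, the Cauchy--Schwarz inequality gives
\begin{equation}\label{initial}
\sum_NN^2\big|\langle P_Nv(0),P_Ne^{-it\Delta}v(t)\rangle\big|\to0\qquad\hbox{as }t\to T.
\end{equation}

An \emph{asymptotic sequence} will mean either $f_n=v(t_n)$ with $t_n\to T$, or $f_n=U_n(0)$ with $U_n\in\NR_E$.

\begin{lemma}[Profiles do not radiate]\label{limits}
Let $f_n$ be an asymptotic sequence, and suppose $g_n^{-1}f_n\wto w\ne0$ with $g_n\in G$. Then $w\in\K_E$. If $f_n=v(t_n)$, the scale $\lambda_n$ of $g_n$ satisfies $\lambda_n^2=o(\ell(t_n))$.
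\end{lemma}

\begin{proof}
Suppose $f_n=v(t_n)$. The function $u_n(t):=g_n^{-1}u(t_n+\lambda_n^2t)$ is a solution on
$$I_n=[a_n,b_n):=[-t_n/\lambda_n^2,\ (T-t_n)/\lambda_n^2)$$
with a nonlinearity $F_n$ in the hull of $F$. By \eqref{twosided},
\begin{equation}\label{un}
\begin{split}
u_n(t)&=e^{it\Delta}z_n^++i\int_t^\infty e^{i(t-s)\Delta}1_{I_n}(s)F_n(u_n(s))\,ds\\
&=e^{it\Delta}z_n^--i\int_{-\infty}^te^{i(t-s)\Delta}1_{I_n}(s)F_n(u_n(s))\,ds,
\end{split}
\end{equation}
where $z_n^+:=g_n^{-1}e^{it_n\Delta}u_+$ and $z_n^-:=g_n^{-1}e^{it_n\Delta}u(0)$. We use \eqref{un} to extend $u_n$ to all $t\in\R$.

We claim that $z_n^\pm\wto0$. If $T=\infty$, this holds because free waves with data in $H$ tend to zero in $L^{2d/(d-2)}$. If $T<\infty$, then $\|g_n^{-1}f_n\|_{\dot H^{-1}}\lesssim b_n$. As $w\neq0$, we have $\liminf b_n>0$, so $\lambda_n\to0$. Since $e^{it_n\Delta}u_+$ and $e^{it_n\Delta}u(0)$ converge in $H$, the claim follows.

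The functions $e^{-it\Delta}u_n(t)$ are bounded in $H$, and their increments are uniformly Lipschitz in $\dot H^{-1}$. After passing to a subsequence, $u_n(t)\wto U(t)$ for every $t$, with $U$ weakly continuous and $U(0)=w$. We may also assume that $F_n\to\tilde F$ locally uniformly, $a_n\to a_*\in[-\infty,0]$ and $b_n\to b_*\in[0,\infty]$.

By Rellich's theorem, $F_n(u_n(s))\wto\tilde F(U(s))$ in $L^{2d/(d+2)}$ for each $s$. When tested against a Schwartz function, the integrands in \eqref{un} are $O((1+|t-s|)^{-3/2})$, by \eqref{fixed} and \eqref{decay}. Dominated convergence shows that $U$ satisfies \eqref{un} with source $1_{(a_*,b_*)}\tilde F(U)$ and with no free terms.

If $a_*$ or $b_*$ were finite, $U$ would vanish at that time, and Lemma \ref{relmass} would give $w=0$. (Mass is used in a similar way in \cite{km}.) So both are infinite and $U\in\NR_E$. As this applies to every subsequence, we also get $\lambda_n^2=o(\ell(t_n))$.

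For $f_n=U_n(0)$ the argument is the same, with $I_n=\R$ and $z_n^\pm=0$.
\end{proof}

\section{The gap theorem}\label{gapsec}

In this section $U\in\NR_E$, its nonlinearity is denoted by $F$, and $k(\tau):=k_\tau(U(0))$. Put $\sigma:=\frac{a-1}{a+1}$.

\begin{proposition}[Smallness improves itself]\label{improve}
Let $0<\eta<1$ and $\tau>0$. If $k(S)\le\eta$ for all $\eta^\sigma\tau\le S\le\eta^{-16}\tau$, then $k(\tau)\lesssim\eta^{1+\sigma/2}$.
\end{proposition}

\begin{proof}
We may take $\tau=1$ and $\eta$ small. We estimate $k_1^+$ from the formula
$$U(0)=-i\int_{-\infty}^0e^{-is\Delta}F(U(s))\,ds.$$
The estimate for $k_1^-$ is symmetric and uses the future integral.

By \eqref{duhamel} and \eqref{wbound}, the integral over $[-\eta^\sigma,0]$ is $O(\eta^{1+\sigma/2})$ in $L^2$. By \eqref{decay}, the integral over $(-\infty,-S_1]$ contributes $O(\eta^2)$ to $k_1^+$ whenever $S_1\ge\eta^{-4}$. There remain the $O(\log\frac1\eta)$ integrals
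$$\Phi_S:=\int_{-2S}^{-S}e^{-is\Delta}F(U(s))\,ds,\qquad S=2^j\eta^\sigma\le\eta^{-4},\quad j\ge0.$$
Again by \eqref{wbound},
\begin{equation}\label{PhiL2}
\|\Phi_S\|_2\lesssim\eta S^{1/2}.
\end{equation}

We split $\Phi_S$ according to the size of $U$. Let $\Lambda_m:=2^m(2S)^{1/2}$ for $0\le m\le m_1$, where $\eta^{-7}\le\Lambda_{m_1}<2\eta^{-7}$, and put
$$\Omega_m(s):=\{|U(s)|\ge\eta\Lambda_m^{-(d-2)/2}\}.$$
The bounds \eqref{level} apply to each of these sets. Write
$$\Phi_S=\Phi^0_S+\sum_{m=1}^{m_1}\Phi_S^m+\Phi_S^\infty$$
by restricting $F(U(s))$ to $\Omega_0$, to $\Omega_m\setminus\Omega_{m-1}$, and to the complement of $\Omega_{m_1}$.

\emph{Small values.} Outside $\Omega_{m_1}$ we have $|F(U)|^2\lesssim\Lambda_{m_1}^{-2}|U|^{2d/(d-2)}$. Hence $\|\Phi_S^\infty\|_2\lesssim S\eta^7\le\eta^3$.

\emph{Intermediate values.} On $\Omega_m\setminus\Omega_{m-1}$ the source is $O(\eta^p\Lambda_m^{-(d+2)/2})$, and this set has measure $O(\Lambda_m^d)$. The restricted source is therefore $O(\eta^p\Lambda_m^{-1})$ in $L^2$ and $O(\eta^p\Lambda_m)$ in $\|\cdot\|_{[-2]}$. By unitarity and \eqref{disp},
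$$\|\Phi_S^m\|_2\lesssim\eta^pS/\Lambda_m,\qquad\sup_{t\ge0}\|e^{it\Delta}\Phi_S^m\|_{[2]}\lesssim\eta^p\Lambda_m/S.$$
Summing the better bound, and then the first bound, gives
$$\sum_{m=1}^{m_1}k_1^+(\Phi_S^m)\lesssim\eta^p,\qquad\sum_{m=1}^{m_1}\|\Phi_S^m\|_2\lesssim\eta^pS^{1/2}.$$

\emph{Large values.} Subtracting the pieces already treated from \eqref{PhiL2}, we find $\|\Phi_S^0\|_2\lesssim\eta S^{1/2}$. On the other hand \eqref{disp}, \eqref{power} and \eqref{level} give
$$\sup_{t\ge0}\|e^{it\Delta}\Phi^0_S\|_{[1+a]}\lesssim S^{-a}(\eta S^{1/2})^a.$$
We interpolate, with weight $\frac2{1+a}$ on the second bound, and obtain
$$\sup_{t\ge0}\|e^{it\Delta}\Phi^0_S\|_{[2]}\lesssim\eta^{\frac{3a-1}{a+1}}S^{-1/2}=\eta^{1+2\sigma}S^{-1/2}.$$

Summing over $S\ge\eta^\sigma$, we conclude that
$$k_1^+(U(0))\lesssim\eta^{1+\sigma/2}+\eta^2+(\eta^3+\eta^p)\log\tfrac1\eta+\eta^{1+3\sigma/2}.$$
Since $1+\sigma/2<a<\min(p,2)$, the first term dominates.
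\end{proof}

\begin{corollary}[Gap theorem]\label{gap}
There are $\eta_0,\eta_*,c\in(0,1)$, depending only on $d,C_0,E$, such that:
\begin{itemize}
\item[(i)] if $R\ge1$ and $k\le\eta_0$ on $[\tau/R,R\tau]$, then $k(\tau)\lesssim R^{-c}$;
\item[(ii)] every non-zero $w\in\K_E$ satisfies $\|w\|_H\ge\eta_*$.
\end{itemize}
\end{corollary}

\begin{proof}
Let $\delta:=\sigma/4$. Choose $\eta_0$ so that Proposition \ref{improve} yields $k(\tau)\le\eta^{1+\delta}$ whenever $\eta\le\eta_0$. Put
$$\eta_j:=\eta_0^{(1+\delta)^j},\qquad R_j:=R\prod_{i<j}\eta_i^{16}\ge R\eta_j^{16/\delta}.$$
By induction, $k\le\eta_j$ on $[\tau/R_j,R_j\tau]$ as long as $R_j\ge1$. The last such $j$ satisfies $\eta_j^{1+\delta}<R^{-\delta/16}$, which proves (i).

If $\|U(0)\|_H$ is small enough, then $k\le\eta_0$ everywhere by \eqref{kenv}, and so $k\equiv0$ by (i). Letting first $\eta\to0$ and then $\Lambda\to0$ in \eqref{level} shows that $U(0)=0$.
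\end{proof}

\section{A critical double Duhamel estimate}\label{ddsec}

We work at frequency $1$ and time $0$. Let $u$ be a solution on $I\ni0$, and extend $u$ and $F(u)$ by zero outside $I$. Write $P:=P_1$. For $S=1,2,4,\dots$ put
$$\Psi^\pm_S:=\int_{S\le\pm s\le2S}e^{-is\Delta}PF(u(s))\,ds.$$
We call weights $(\omega_S)_{S\ge L}$ \emph{admissible} if there are splittings $\Psi_S^\pm=A^\pm_S+B^\pm_S$ in $L^2$ with
$$\|B_S^\pm\|_2\lesssim\omega_S,\qquad|\langle A_S^-,A^+_{S'}\rangle|\lesssim\omega_S\omega_{S'}\qquad(S,S'\ge L).$$
The times occurring in $\Psi^-_S$ and $\Psi^+_{S'}$ are at least $\sqrt{SS'}$ apart. By \eqref{disp}, the second condition therefore holds if, for one value of $\beta$ and all $S\ge L$,
\begin{equation}\label{typeA}
A_S^\pm=\int_{S\le\pm s\le2S}e^{-is\Delta}f(s)\,ds,\qquad S^{-\beta/2}\int_{S\le\pm s\le2S}\|f(s)\|_{[-\beta]}\,ds\lesssim\omega_S.
\end{equation}

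The bound \eqref{fixed} gives only $\beta=2$ and $\omega_S=1$, which is not summable. The obstruction is the low frequency part of the potential. That part changes slowly, whereas waves of unit frequency cross it quickly. The following standard consequence of restriction theory (compare \cite{rv}) makes this quantitative.

\begin{lemma}\label{ST}
Let $Q$ be a fixed multiplier with smooth symbol supported in $\frac12\le|\xi|\le2$. Let $0\le\nu\le\frac12$ and $\frac1\rho=\frac1{d+1}+\frac\nu d$. If $|f|\le Z|\psi|$ on $\R\times\R^d$, then
$$\Big\|\int e^{-is\Delta}Qf(s)\,ds\Big\|_2\lesssim\|Z\|_{L^\rho_xL^\infty_s}\Big(\int\|\psi(s)\|_{[\nu]}^2\,ds\Big)^{1/2}.$$
\end{lemma}

\begin{proof}
Let $q_0:=\frac{2(d+1)}{d-1}$. The Stein--Tomas theorem \cite{stein} states that $\|\widehat{\phi\,d\omega}\|_{L^{q_0}(\R^d)}\lesssim\|\phi\|_{L^2(S^{d-1})}$. Write $e^{is\Delta}Q^*\phi$ in polar coordinates in $\xi$. Plancherel's theorem in $s$ and Minkowski's inequality then give
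$$\|e^{is\Delta}Q^*\phi\|_{L^{q_0}_xL^2_s}\lesssim\|\phi\|_2.$$
With $q:=\frac{2d}{d-2\nu}\ge2$ we have $\frac1{q_0}+\frac1\rho+\frac1q=1$ and $\|\psi\|_{L^q_xL^2_s}\le\|\psi\|_{L^2_sL^q_x}$. The claim follows by duality and H\"older's inequality.
\end{proof}

Set
$$\beta_0:=\min\Big(2+\gamma,\frac d2\Big)\in(2,3],\quad\sigma_1:=\frac1{20(d+1)},\quad\nu_0:=\sigma_1(\beta_0-2),\quad\mu:=\frac{\nu_0}2.$$

\begin{proposition}\label{epoch}
Let $0\le\nu\le\nu_0$, and define
$$m(s):=\|P_{>1}u(s)\|_2+\|\nabla P_{\le1}u(s)\|_{[\nu]}\lesssim1,\qquad m_S^2:=\frac1S\int_{|s|\le2S}m(s)^2\,ds.$$
Then the weights $\omega_S=S^{-\mu}m_S$ are admissible, and \eqref{typeA} holds with $\beta=\beta_0-\nu$.
\end{proposition}

\begin{proof}
Put $Q_0:=P$ and $Q_j:=P\Delta^{-1}\partial_j$ for $1\le j\le d$. Then
\begin{equation}\label{fj}
PF(u)=\sum_{j=0}^dQ_jf_j,\qquad f_0:=F(u)-F(P_{\le1}u),\quad f_j:=\partial_jF(P_{\le1}u).
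\end{equation}
Let $\psi_0:=P_{>1}u$ and $\psi_j:=\nabla P_{\le1}u$ for $j\geq1$. We have
\begin{equation}\label{fjbound}
|f_j|\lesssim(|u|+|P_{\le1}u|)^\gamma|\psi_j|.
\end{equation}
Take $M:=S^{-1/2+\sigma_1}\le1$. By \eqref{fjbound} we can split $f_j=f_j'+f_j''$ pointwise, with
$$|f'_j|\lesssim(|P_{>M}u|+|P_{>1}u|)^\gamma|\psi_j|,\qquad|f_j''|\lesssim|P_{\le M}u|^\gamma|\psi_j|.$$
The $f_j'$ define $A_S^\pm$ and the $f_j''$ define $B_S^\pm$.

The function $|P_{>M}u|+|P_{>1}u|$ is $O(M^{-1})$ in $L^2$ and $O(1)$ in $\|\cdot\|_{[1]}$. Since $2\le\beta_0\le2+\gamma$, its $\gamma$-th power is $O(M^{2-\beta_0})$ in $L^{d/\beta_0}$. H\"older's inequality, and Bernstein's inequality when $j=0$, give $\|Q_jf_j'\|_{[-\beta]}\lesssim M^{2-\beta_0}m(s)$. This proves \eqref{typeA}, because
$$S^{1-\beta/2}M^{2-\beta_0}=S^{\nu/2-\nu_0}\le S^{-\mu}.$$

For $r\ge\frac{2d}{d-2}$, Bernstein's inequality, the equation and \eqref{fixed} show that on $I$
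$$\|P_{\le M}u\|_{L^r}+M^{-2}\|\partial_sP_{\le M}u\|_{L^r}\lesssim M^{\frac{d-2}2-\frac dr}.$$
Integrating in time, we get $\|P_{\le M}u\|_{L^r_xL^\infty_s(|s|\le2S)}\lesssim SM^2\cdot M^{\frac{d-2}2-\frac dr}$. Apply Lemma \ref{ST} with $r=\gamma\rho$, and with $0$ in place of $\nu$ when $j=0$. The result is
$$\|B^\pm_S\|_2\lesssim(SM^2)^\gamma M^{1+\frac1{d+1}-\nu}S^{1/2}m_S\le S^{-\frac1{2(d+1)}+5\sigma_1}m_S\le S^{-\mu}m_S.\qedhere$$
\end{proof}

Now let $u$ be a solution on $[0,T)$, and fix a time $t$ and a frequency $N$. Translate in time and rescale so that these become $0$ and $1$. Let $h$ and $e$ be the rescaled versions of $P_Nv(t)$ and $P_Ne^{it\Delta}v(0)$; thus $\|h\|_2\sim\|P_Nv(t)\|_H$. For $U\in\NR_E$ use the same notation with $v=U$ and $e=0$. For dyadic $L\ge1$, \eqref{twosided} reads
\begin{equation}\label{hsplit}
h=\Theta_L^++\Gamma^+_L=e+\Theta^-_L+\Gamma^-_L,
\end{equation}
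where
$$\Theta^\pm_L:=\pm i\int_{0\le\pm s\le L}e^{-is\Delta}PF(u(s))\,ds,\qquad\Gamma_L^\pm:=\pm i\sum_{S\ge L}\Psi_S^\pm.$$
By \eqref{duhamel} all these terms are $O(1)$ in $L^2$, and
\begin{equation}\label{near}
\|\Theta^\pm_L\|_2\lesssim\sup_{s\in I,\,|s|\le L}\|u(s)-e^{is\Delta}u(0)\|_2.
\end{equation}

\begin{corollary}\label{dd}
For $L'\ge L$ we have
\begin{equation}\label{decorrelate}
|\langle\Gamma^-_L,\Gamma^+_{L'}\rangle|\lesssim L^{-\mu}.
\end{equation}
If $(\omega_S)_{S\ge L}$ is admissible and $D:=\|\Theta_L^+\|_2+\|\Theta^-_L\|_2+\sum_{S\ge L}\omega_S$, then
\begin{equation}\label{hbound}
\|h\|_2^2\lesssim D^2+D\|e\|_2+|\langle e,h\rangle|.
\end{equation}
\end{corollary}

\begin{proof}
For summable weights, the sums of the $B_S^\pm$ converge in norm, so the sums of the $A^\pm_S$ converge weakly. The pairing of the latter two sums is an iterated limit, and is $O((\sum\omega_S)^2)$. With $\omega_S=S^{-\mu}$ and $\|\Gamma^\pm\|_2\lesssim1$, this gives \eqref{decorrelate}. In general, \eqref{hsplit} gives $|\langle h-e-b^-,h-b^+\rangle|\lesssim D^2$ for some $b^\pm$ with $\|b^\pm\|_2\lesssim D$. Expanding yields \eqref{hbound}.
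\end{proof}

\section{Constructing the $G$-compact attractor}\label{attractor}

\begin{proposition}\label{profiles}
Every asymptotic sequence has a subsequence with
$$f_n=\sum_{j=1}^{J'}g_{j,n}w_j+r_n,\qquad J'\le4E/\eta_*^2,$$
where the $w_j\in\K_E\setminus\{0\}$ and $g_{j,n}$ are as in \eqref{gerard}, and $r_n\to0$ in $L^{2d/(d-2)}$ and in $\dot B^1_{2,\infty}$.
\end{proposition}

\begin{proof}
Apply \eqref{gerard}. The profiles lie in $\K_E$ by Lemma \ref{limits}, so there are at most $4E/\eta_*^2$ of them by Corollary \ref{gap}(ii). Hence $\|r_n\|_{[1]}\to0$.

It remains to show that $\|P_{N_n}r_n\|_H\to0$ for an arbitrary sequence $N_n$. Rescale $N_n$ to $1$ and use \eqref{hsplit}, suppressing the index $n$. Write $h=h_1+Pr$, where $h_1$ is the contribution of the profiles. For fixed $L\le L'$,
$$\|Pr\|_2^2=\langle Pr,\Theta^+_{L'}-h_1\rangle+\langle e+\Theta_L^-+\Gamma^-_L-h_1,\Gamma^+_{L'}\rangle.$$
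We estimate the six resulting terms.

For $|s|\le L'$ the kernel of $e^{is\Delta}P^2$ has $L^1$ norm $O_{L'}(1)$. So \eqref{fixed} gives $|\langle Pr,\Theta^+_{L'}\rangle|\lesssim_{L'}\|r\|_{[1]}\to0$.

Given $\delta>0$, approximate each $w_j$ in $H$ by a function whose Fourier transform lies in $C_c^\infty(\R^d\setminus\{0\})$. This writes $h_1$, uniformly in $n$, as a term of size $O(\delta)$ in $L^2$ plus a term of size $O_\delta(1)$ in $L^1\cap L^2$. It follows that $\langle Pr,h_1\rangle\to0$.

By \eqref{decay}, $\|e^{is\Delta}\Gamma^+_{L'}\|_{[2]}\lesssim(L')^{-1/2}$ for $s\le0$. Also $\|PF(u)\|_{[-2]}\lesssim1$ by \eqref{fixed}. Therefore
$$|\langle h_1,\Gamma_{L'}^+\rangle|\lesssim\delta+C_\delta(L')^{-1/2},\qquad|\langle\Theta^-_L,\Gamma^+_{L'}\rangle|\lesssim L(L')^{-1/2}.$$

The term $\langle\Gamma^-_L,\Gamma^+_{L'}\rangle$ is $O(L^{-\mu})$ by \eqref{decorrelate}. Finally, $\langle e,\Gamma^+_{L'}\rangle$ is either zero or bounded by the sum in \eqref{initial} at the time $t_n+L'N_n^{-2}$, and so tends to zero. Altogether,
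$$\limsup_n\|Pr\|_2^2\lesssim\delta+L^{-\mu}+(C_\delta+L)(L')^{-1/2}.$$
Let $L'\to\infty$, and then $L\to\infty$ and $\delta\to0$.
\end{proof}

On the attractor itself there is no loss in the summation index.

\begin{proposition}\label{strong}
If $f_n=U_n(0)$ with $U_n\in\NR_E$, then $r_n\to0$ in $H$ in Proposition \ref{profiles}.
\end{proposition}

\begin{proof}
We first show that for $U\in\NR_E$ and $R\ge1$,
\begin{equation}\label{polyn}
k_S(U(0))\le\eta_0\ \hbox{ whenever }R^{-1}\le N\sqrt S\le R\quad\Longrightarrow\quad\|P_NU(0)\|_H\lesssim R^{-c\mu}.
\end{equation}
Take $N=1$ and a dyadic $L$ with $R^c/2<L\le R^c$. Corollary \ref{gap}(i) gives $k_L(U(0))\lesssim R^{-c}$. By \eqref{near} and \eqref{wbound}, $\|\Theta_L^\pm\|_2\lesssim R^{-c/2}$. Now use \eqref{hbound} with $e=0$ and $\omega_S=S^{-\mu}$.

By \eqref{kenv} and Proposition \ref{profiles}, there is $R_0$ such that, for large $n$, we have $k_S(f_n)\le\eta_0$ whenever $\sqrt S$ differs from every $\lambda_{j,n}$ by a factor of at least $R_0$. By \eqref{polyn} it follows that
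$$\|P_Nf_n\|_H\lesssim_{R_0}\sum_{j=1}^{J'}\min\Big(N\lambda_{j,n},\frac1{N\lambda_{j,n}}\Big)^{c\mu}.$$
Thus the frequencies differing from every $\lambda_{j,n}^{-1}$ by a factor greater than $R$ contribute $o(1)$ to $\|r_n\|_H$ as $R\to\infty$, uniformly in large $n$. The other $O(\log R)$ frequencies contribute $o(1)$ as $n\to\infty$, by Proposition \ref{profiles}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
The set $\K_E$ is closed by Lemma \ref{limits}. It is $G$-precompact, with a number of components depending only on $E/\eta_*^2$, by Corollary \ref{gap}(ii), Proposition \ref{strong} and Lemma \ref{criterion}. The inclusion $\K_E\subset L^2$ is Proposition \ref{finitemass} below.

Part (ii) follows from Proposition \ref{profiles} and Lemma \ref{limits}. Indeed $r_n$ is bounded in $\dot B^1_{2,2}$ and tends to zero in $\dot B^1_{2,\infty}$, so it tends to zero in $\dot B^1_{2,q}$ for all $q>2$. The last assertion holds because $t_n$ was arbitrary.
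\end{proof}

\section{Convergence in the energy norm}\label{energysec}

In the presence of radiation \eqref{polyn} is not available. We instead bound $\|P_Nv(t)\|_H$ by a small multiple of a square-summable sequence. For $0<\vartheta\le\frac1{10}$ define the frequency envelope
$$\eps_t(M):=\sum_N\min(N/M,M/N)^\vartheta\|P_Nu(t)\|_H.$$
It satisfies $\eps_t(M')\le\max(M/M',M'/M)^\vartheta\eps_t(M)$ and $\sum_N\eps_t(N)^2\lesssim_\vartheta1$.

\begin{lemma}[Superlinear mass estimate]\label{super}
There is $\kappa=\kappa(d)\in(0,1)$ with the following property. Let $u$ be a solution on $I\ni0$. Suppose that $\eps_0(\tau^{-1/2})\le\eps\le1$ and $1\le Y\le\eps^{-\kappa}$. Then for $t\in I$ with $|t|\le\tau$,
\begin{equation}\label{super1}
\|u(t)-e^{it\Delta}P_{\le Y\tau^{-1/2}}u(0)\|_2\lesssim\tau^{1/2}\eps Y^{-1/2}.
\end{equation}
In particular $\|u(t)-e^{it\Delta}u(0)\|_2\lesssim\tau^{1/2}\eps^{1+\kappa/2}$.
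\end{lemma}

\begin{proof}
By a dyadic rescaling we may assume $\tau\sim1$. Let $z:=e^{it\Delta}P_{\le Y}u(0)$ and $W:=u-z$. Then $\|W(0)\|_2\lesssim\eps Y^{-1/2}$, and Bernstein's inequality gives
\begin{equation}\label{zbound}
\|z(t)\|_{[s]}\lesssim\eps Y^{s-1+\vartheta},\qquad1+\vartheta\le s\le d/2.
\end{equation}
We use this with $s=1+a$, and with $s=1+1/p$, which corresponds to $L^{2p}$. Since $|V|\lesssim|W|^\gamma+|z|^\gamma$, Lemma \ref{relmass} and \eqref{power} show that $X:=\sup_{|t|\le\tau}\|W(t)\|_2$ obeys
$$X^2\lesssim\eps^2Y^{-1}+\eps Y^2X^a+\eps^pY^2X.$$
Hence $X\lesssim\eps Y^{-1/2}+(\eps Y^2)^{1/(2-a)}+\eps^pY^2$. Both $\frac1{2-a}$ and $p$ exceed $1$, so the first term dominates if $\kappa$ is small. For the last assertion take $Y=\eps^{-\kappa}$.
\end{proof}

From now on $\vartheta:=\mu\kappa/1000$. Let $m_{N,S}(t)$ be the quantity $m_S$ of Proposition \ref{epoch}, with $\nu=\nu_0$, after $(t,N)$ has been normalised to $(0,1)$. Define
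$$\mathcal A_N(t):=\begin{cases}\eps_t(N)&\hbox{in cases (a), (b) of Theorem \ref{energy}},\\[2pt]
\big(\sum_{S\ge1}S^{-\mu}m_{N,S}(t)^2\big)^{1/2}&\hbox{in case (c)}.\end{cases}$$

\begin{proposition}\label{smallD}
For every $\delta>0$ there is $\eps_*>0$ such that, whenever $\eps_t(N)\le\eps_*$, the estimate \eqref{hbound} holds at $(t,N)$ with
$$D\le\delta\big(\eps_t(N)+\mathcal A_N(t)\big).$$
\end{proposition}

\begin{proof}
Normalise $(t,N)$ to $(0,1)$ and write $\eps:=\eps_0(1)$, which we may assume is positive. For fixed $L$ and small $\eps$, Lemma \ref{super} and \eqref{near} give
\begin{equation}\label{near2}
\|\Theta^\pm_L\|_2\lesssim L\eps^{1+\kappa/2}.
\end{equation}

\emph{Case} (c). By Proposition \ref{epoch} and the Cauchy--Schwarz inequality, $\sum_{S\ge L}\omega_S\lesssim L^{-\mu/2}\mathcal A_N$. Choose $L$ large, then choose $\eps_*$ small and use \eqref{near2}.

\emph{Case} (b). Take $\nu=\nu_0\geq\vartheta$. The free wave $e^{is\Delta}u(0)$ contributes $O(\eps)$ to $m(s)$. By \eqref{kenv} and \eqref{wbound} we therefore have $m(s)\lesssim S^{(1+\vartheta)/2}\eps$ for $|s|\le2S$.

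Split each $f_j$ in \eqref{fj} at $|x|=S/4$. The radial Sobolev inequality and \eqref{fjbound} give $|f_j|\lesssim|x|^{-2}|\psi_j|$. So the exterior parts are $O(S^{-2+\nu_0}m(s))$ in $L^2$; they define $B_S^\pm$. The interior parts are $O(S^{d/2}m(s))$ in $L^1$; they define $A_S^\pm$.

By non-stationary phase, the kernel of $Q_j^*Q_{j'}e^{i\tau\Delta}$ is $O(|\tau|^{-10d})$ on $|x-y|\le|\tau|/4$. Only this region occurs in $\langle A_S^-,A_{S'}^+\rangle$, since there $|\tau|\ge S+S'$. Thus $\omega_S=S^{-1/4}\eps$ is admissible, and we conclude as in case (c).

\emph{Case} (a). Here $\gamma=1$ and $\beta_0=3$, and $\|\cdot\|_{[-3]}$ is the $L^1$ norm. Put
$$Y:=\eps^{-\kappa/100},\qquad L\sim Y^{70},\qquad S_1:=\eps^{-2/\mu},\qquad\tilde\eps:=2\eps^{1-\kappa/1000}.$$
Then $\eps_0(\tau^{-1/2})\le\tilde\eps$ for $1\le\tau\le2S_1$. By Lemma \ref{super},
$$\|\Theta_L^\pm\|_2\lesssim Y^{35}\tilde\eps^{1+\kappa/2}\lesssim\eps^{1+\kappa/10}.$$
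For $S>S_1$ use Proposition \ref{epoch} with $\nu=0$. This gives \eqref{typeA} with $\beta=3$, and weights of total size $O(\eps^2)$.

For $L\le S\le S_1$, put $M:=Y(2S)^{-1/2}$ and $z:=e^{is\Delta}P_{\le M}u(0)$. We have
$$PF(u)=\sum_{j=1}^6Q_j\partial_jF(u),\qquad|\nabla F(u)|\lesssim|u-z||\nabla u|+|z||\nabla u|,$$
and we split $\partial_jF(u)$ accordingly. By \eqref{super1} the first part is $O(S^{1/2}\tilde\eps Y^{-1/2})$ in $L^1$. It therefore obeys \eqref{typeA} with $\beta=3$ and $\omega_S=\tilde\eps Y^{-1/2}$.

For the second part, the rescaled form of \eqref{zbound} gives
$$\|z\|_{L^7}+M^{-2}\|\partial_sz\|_{L^7}\lesssim\tilde\eps Y^\vartheta M^{8/7}.$$
Apply Lemma \ref{ST} with $\nu=0$ and $\rho=7$. The $L^2$ norm of the corresponding integral is
$$\lesssim SM^2\cdot\tilde\eps Y^\vartheta M^{8/7}\cdot S^{1/2}\lesssim\tilde\eps Y^4S^{-1/14}\lesssim\tilde\eps Y^{-1}.$$

Both ranges of $S$ use $\beta=3$, so the combined weights are admissible. Since $\tilde\eps Y^{-1/2}=2\eps^{1+\kappa/250}$, we obtain $D\lesssim\eps^{1+\kappa/250}\log\frac1\eps$, which suffices.
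\end{proof}

\begin{proof}[Proof of Theorem \ref{energy}]
Let $\mathcal S(t):=\sum_{N\ge\ell(t)^{-1/2}}\mathcal A_N(t)^2$. We claim that $r_n\to0$ in $H$ in \eqref{decomp} whenever $\mathcal S(t_n)$ is bounded.

Let $\mathcal R_n$ be the set of dyadic $N$ which differ by a factor greater than $R$ from each of $1$, $\ell(t_n)^{-1/2}$ and the $\lambda_{j,n}^{-1}$. The other $O(\log R)$ frequencies of $r_n$ tend to zero, by Theorem \ref{main}. The profiles have uniformly small energy on $\mathcal R_n$ when $R$ is large. So it suffices to prove
\begin{equation}\label{goal}
\lim_{R\to\infty}\limsup_n\sum_{N\in\mathcal R_n}\|P_Nv(t_n)\|_H^2=0.
\end{equation}

By \eqref{twosided} and \eqref{fixed},
$$\|P_Nv(t)\|_H\lesssim N^2\ell(t)+1_{T=\infty}\|P_Nv(0)\|_H.$$
This disposes of the frequencies $N<\ell(t_n)^{-1/2}/R$.

For the remaining $N\in\mathcal R_n$, fix $\delta>0$. The envelope of a fixed element of $H$ tends to zero at frequencies $0$ and $\infty$, and the envelope of $r_n$ tends to zero uniformly. Hence \eqref{decomp} shows that $\eps_{t_n}(N)\le\eps_*$ on $\mathcal R_n$ once $R$ and $n$ are large. Sum \eqref{hbound} over these $N$, using Proposition \ref{smallD}, the Cauchy--Schwarz inequality and \eqref{initial}. The sum is $O(\delta^2+\delta)+o(1)$, with a constant depending on $\sup_n\mathcal S(t_n)$. This proves \eqref{goal} and the claim.

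In cases (a) and (b) we have $\mathcal S\lesssim1$ at all times, and the proof is complete.

In case (c), put
$$b_N(s):=\sum_{N'}\min\big((N'/N)^{\nu_0},N/N'\big)\|P_{N'}u(s)\|_H.$$
Then $\sum_Nb_N(s)^2\lesssim1$, and $m_{N,S}(t)^2$ is bounded by a constant times the mean of $b_N^2$ over $|s-t|\le2S/N^2$. Average over $t\in I_\tau$. By Fubini's theorem, the frequencies with $S/N^2\le\tau$ contribute $O(1)$ to the mean of $\sum_Nm_{N,S}^2$. There are only $O(\log2S)$ other frequencies $N\ge(2\tau)^{-1/2}$, and each contributes $O(1)$. Summing in $S$, we see that $\mathcal S$ has mean $O(1)$ on $I_\tau$.

By the claim, \eqref{distH} holds along the set $\{\mathcal S\le\Lambda\}$ for each $\Lambda$. The complement of this set has relative measure $O(1/\Lambda)$ in $I_\tau$. So for each $\delta>0$, the times at which the distance in \eqref{distH} exceeds $\delta$ have density zero. Letting $\delta$ decrease to zero sufficiently slowly as $t\to T$ gives (c).
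\end{proof}

\section{Finite mass}\label{masssec}

For global solutions which are compact modulo symmetries and have frequency scale bounded below, finite mass was proved by Killip and Visan \cite{kv}. We end with a double Duhamel integral as they do, but take the necessary decay from Proposition \ref{improve}.

\begin{proposition}\label{finitemass}
If $U\in\NR_E$, then $U(0)\in L^2$.
\end{proposition}

\begin{proof}
Constants here may depend on $U$. By \eqref{kenv}, $k(\tau)=k_\tau(U(0))$ tends to zero as $\tau\to\infty$. So Corollary \ref{gap}(i) gives $k(\tau)\lesssim\tau^{-\alpha}$ for $\tau\ge1$ and some $0<\alpha<\frac12$.

Apply Proposition \ref{improve} with $\eta$ a large multiple of $\tau^{-\alpha/(1+\sigma\alpha)}$. We obtain the same bound with exponent $\alpha'=\alpha\frac{1+\sigma/2}{1+\sigma\alpha}$, that is,
$$\frac1{\alpha'}-2=\frac1{1+\sigma/2}\Big(\frac1\alpha-2\Big).$$
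By iteration, $k(\Lambda^2)\le C_\delta\Lambda^{\delta-1}$ for all $\Lambda\ge1$ and $\delta>0$.

Split $F(U(s))$ into level sets as in the proof of Proposition \ref{improve}. This time use \eqref{level} with $\Lambda=2^m(1+|s|)^{1/2}$, $m\ge0$, and $\eta=C_\delta\Lambda^{\delta-1}$. Since $a<p$, for small $\delta$ we get
$$\|F(U(s))\|_{[-1-a]}\lesssim(1+|s|)^{a\delta/2}+\sum_\Lambda\Lambda^{p(\delta-1)+a}\lesssim(1+|s|)^{a\delta/2}.$$
Pair the past and future Duhamel formulae for $(P_{\le1}-P_{\le M})U(0)$, where $M<1$. By \eqref{disp} and Bernstein's inequality,
$$\|(P_{\le1}-P_{\le M})U(0)\|_2^2\lesssim\int_0^\infty\!\!\int_0^\infty(1+s+s')^{-1-a+a\delta}\,ds\,ds'.$$
The integral is finite for small $\delta$, because $a>1$. Now let $M\to0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{masscor}]
Constants here may depend on the mass. By Lemma \ref{relmass}, $u(t)$ is bounded in $L^2$. Hence $u_+\in L^2$, and $v(t)$ is bounded in $L^2$. Since $\|g_{j,n}^{-1}v(t_n)\|_2\lesssim\lambda_{j,n}^{-1}$ and $w_j\ne0$, the scales are bounded above. As $w_j\in L^2$, it follows that $\|P_{\le M}g_{j,n}w_j\|_2\to0$ as $M\to0$, uniformly in $n$.

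The low frequencies of $v$ are treated as in \cite{tao}. By \eqref{power}, $\|F(u)\|_{[-1-a]}\lesssim1$. Pairing the two formulae in \eqref{twosided} gives
$$\limsup_{t\to T}\|P_{\le M}v(t)\|_2^2\lesssim\int_0^\infty\!\!\int_0^\infty\min\Big(M^2,\frac1{s+s'}\Big)^{1+a}ds\,ds'\lesssim M^{2(a-1)}.$$
So the low frequencies of $r_n$ are small in $L^2$. The high frequencies are small because $r_n$ is bounded in $H$, and each fixed frequency tends to zero by Theorem \ref{main}.
\end{proof}

\appendix

\section{A criterion for $G$-precompactness}

\begin{lemma}\label{criterion}
Let $X\subset H$ be $G$-invariant, with $0<\eta^2\le\|f\|_H^2\le E$ for all non-zero $f\in X$. Suppose every sequence in $X$ has a subsequence of the form $f_n=\sum_jg_{j,n}w_j+o_H(1)$, with $w_j\in X\setminus\{0\}$ and $\sum_j\|w_j\|_H^2\le\limsup\|f_n\|_H^2$. Then $X$ is $G$-precompact, with a number of components depending only on $E/\eta^2$.
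\end{lemma}

\begin{proof}
If $K\ni0$ is compact, then $J(GK)$ is closed. Indeed, any sequence in $GK$ has a subsequence converging weakly to an element of $GK$, and we can apply this to each summand.

Let $X_m:=\{f\in X:\|f\|_H^2\le m\eta^2\}$, so that $X_0\subset\{0\}$. Suppose inductively that $X_{m-1}\subset J(GK)$ with $K\ni0$ compact. Put $Y:=(mJ)(GK)$ and
$$Z_i:=\{f\in X_m:2^{-i-1}<\dist_H(f,Y)\le2^{-i}\}.$$
These sets cover $X_m\setminus Y$, and are empty when $-i$ is large.

A decomposition of a sequence in $Z_i$ has exactly one profile. Otherwise it would have at most $m$ profiles, all in $X_{m-1}$, and the sequence would approach $Y$. Consequently there is a finite subset of $Z_i$ such that every $G$-orbit in $Z_i$ passes within $\eta/2$ of it. Let $Z_i'$ be the set of points of $Z_i$ within $\eta/2$ of this finite subset, so that $Z_i=GZ_i'$.

The set $Z_i'$ is precompact. A sequence in it has a subsequence $g_nw+o_H(1)$, and no further subsequence tends weakly to zero. So $g_n$ stays in a compact subset of $G$.

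Cover $Z_i'$ by finitely many balls of radius $2^{-i}$ centred in $Z_i'$. From the points of $Z_i'$ in each ball, subtract an element of $Y$ within $2^{1-i}$ of its centre. We obtain $Z_i'\subset Y+K_i$, with $K_i$ precompact and of norm $O(2^{-i})$. The closure $K'$ of $\{0\}\cup\bigcup_iK_i$ is compact. Since $Y$ is $G$-invariant,
$$X_m\subset Y+GK'\subset(mJ+1)\big(G(K\cup K')\big).$$
This closes the induction.
\end{proof}

\end{document}
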